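\documentclass{amsart}
\usepackage{amssymb,stmaryrd,enumerate}
\usepackage[colorlinks]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bU}{\mathbf{U}}
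\newcommand{\TT}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\RG}{\mathrm{R}\Gamma}

\begin{document}

\title[$p$-converse theorems for ring class twists]{$p$-converse theorems for ring class twists\\ of elliptic curves at potentially ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

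\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication, $K$ an imaginary quadratic field and $\chi$ a ring class character of $K$. Let $p$ be an odd prime of potentially good ordinary reduction which is unramified in $K$. We prove that if the $\chi$-part of the $p^\infty$-Selmer group has corank $r\in\{0,1\}$, then $L(E/K,\chi,s)$ vanishes to order $r$ at $s=1$. There is no hypothesis on $E[p]$, on the order or conductor of $\chi$, or on the splitting of the bad primes, and $p$ may be inert. The proof combines Hermitian theta series of degree two with level raising at a $p$-adic weight.

A consequence is the $p$-converse theorem for $E$ over complex cubic fields.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}
Let $E/\Q$ be an elliptic curve without CM, $K$ an imaginary quadratic field, and $\chi$ a character of $\Gal(K'/K)$ for a ring class field $K'$. For a prime $p$ put
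\[
r_p(E,\chi)=\dim H^1_f(K,V_pE\otimes\chi).
\]
This is the corank of the $\chi$-part of $\Sel_{p^\infty}(E/K')$. The equivariant Birch--Swinnerton-Dyer Conjecture asserts that
\begin{equation}\label{BSD}
\ord_{s=1}L(E/K,\chi,s)=\dim\,(E(K')\otimes\mathbf C)^\chi=r_p(E,\chi).
\end{equation}
Extensions of the work of Gross--Zagier and Kolyvagin prove \eqref{BSD} when the left side is at most $1$ \cite{BD90,YZZ,Nek07a,Nek12}. The $p$-converse problem is to prove it when the right side is at most $1$.

If $\chi^2=1$, this is a question about elliptic curves over $\Q$. There the imaginary quadratic field in the proof is auxiliary, and one chooses it so that $p$ and the bad primes split. If $\chi^2\neq1$, the field $K$ is dictated by the irreducible Artin representation $\mathrm{Ind}_K^\Q\chi$, and no such choice is possible. Our main result covers this case.

\begin{maintheorem}\label{thmA}
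Let $E/\Q$ be an elliptic curve without CM, $K$ any imaginary quadratic field and $\chi$ any ring class character of $K$. Let $p>2$ be a prime which is unramified in $K$ and at which $E$ has potentially good ordinary reduction. For $r\in\{0,1\}$,
\[
r_p(E,\chi)=r\ \Longrightarrow\ \ord_{s=1}L(E/K,\chi,s)=r,
\]
and then \eqref{BSD} holds.
\end{maintheorem}

For each triple $(E,K,\chi)$ this applies to a set of primes of density one. Eisenstein primes, inert primes, and primes dividing the order or the conductor of $\chi$ are allowed. Theorem~\ref{main} is more general: it treats weight two newforms with trivial character, and potentially multiplicative primes without an exceptional zero.

\subsection{Method of proof and outline of the paper}
Sections~\ref{sec1} and~\ref{sec2} set up Selmer groups, toric periods and Heegner classes in two variables, a weight variable and an anticyclotomic variable.

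Section~\ref{sec3} proves a rank zero converse for $p$-adic eigenforms $\phi$ on a definite quaternion algebra $B$ (Theorem~\ref{rankzero}). We regard $B$ as a Hermitian plane over $K$ and form the theta series of $\phi$ on $\mathrm U(2,2)$ modulo $p^n$. Its singular Fourier coefficients are combinations of toric periods of $\phi$. One of its nonsingular coefficients is a fixed multiple of a single value of $\phi$. So if the periods vanish, we obtain a nonzero $p$-adic cusp form, with Galois representation $V\oplus\one\oplus\eps$, and Ribet's method produces a Selmer class. No non-vanishing theorem modulo $p$ is needed, which is why $E[p]$ plays no role.

Section~\ref{sec4} treats rank one. Suppose that the Selmer rank is one and the Heegner point is torsion. Then the Heegner class vanishes on a curve in the two-variable family. We raise the level at a prime $q$, at a point of this curve of $p$-adic weight. This gives a family on a definite quaternion algebra whose toric period also vanishes on a curve. At a general point of the new curve the Selmer group is zero and the monodromy at $q$ is nonzero. This contradicts Section~\ref{sec3}.

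\subsection{Relation to previous works}
For $\chi=1$, converse theorems were proved under residual hypotheses in \cite{SU14,Ski,Zha}, and at Eisenstein primes in \cite{CGLS}. Keller and Yin \cite{KY} reached Eisenstein primes of potentially good ordinary reduction, and their paper was the starting point for this one. OpenAI \cite{OA} has since announced the converse for every $E/\Q$ and every $p$; see also \cite{BT}. That covers Theorem~\ref{thmA} when $\chi^2=1$. We do not use it.

For general $\chi$, the closest results we know are the twisted main conjectures of Castella--Sano \cite[Appendix~A]{CS} and the divisibility of Castella--Liu--Wan \cite{CLW} at split primes. Both are proved under further hypotheses. Lei--Neamti \cite{LN} prove the Euler system divisibility at potentially ordinary primes, split or not, in the residually irreducible case.

Several ideas are borrowed. Deforming a non-tempered form to obtain a Selmer class is due to Bella\"iche--Chenevier and Skinner--Urban \cite{BC,SU06}. The use of a theta lift whose boundary values are controlled by a toric period appears in \cite{OA}, for signature $(3,1)$ and split $p$. Passing from Heegner points to definite periods is the Jochnowitz congruence of \cite{BD99}, used for converse theorems in \cite{Zha,Swe}. Level raising at $p$-adic weights was studied in \cite{New}.

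We use the endoscopic classification for $\mathrm U(2,2)$ \cite{Mok} as a published result, in Proposition~\ref{galois} only. Our theorems inherit its dependence on the stabilization of the twisted trace formula.

\subsection{The remaining primes}
We do not obtain the converse for ring class twists at every prime. Potentially supersingular primes are excluded because the argument relies on the ordinary filtration. We also do not treat CM curves, exceptional zeros, $p=2$, or $p$ ramified in $K$.

\subsection{Applications}
Corollary~\ref{cubic} gives the $p$-converse for $E$ over cubic fields of negative discriminant. Corollary~\ref{ringclass} gives a criterion for the finiteness of $\Sha$ over ring class fields.

\subsection{Conventions}
We fix $\overline\Q_p\cong\mathbf C$. The field $\Phi$ is a finite extension of $\Q_p$, enlarged when necessary, with integers $\cO$. We write $\eps$ for the cyclotomic character, of Hodge--Tate weight $1$, and $\eta_K$ for the quadratic character of $K$. We write $c$ for a complex conjugation and $\Fr_w$ for a chosen lift of arithmetic Frobenius. Class field theory sends uniformizers to geometric Frobenius elements. Thus $\eps(a)=|a|$ on $K_w^\times$ for $w\nmid p$, and $\eps(a)=\Nm(a)|a|$ for $w\mid p$. We put $K_\ell=K\otimes\Q_\ell$ and $O_\ell=\cO_K\otimes\Z_\ell$. The finite adeles are $\A_f$, and those away from $p$ are $\A_f^p$. Groups act on functions by right translation. For a condition $C$, the symbol $[C]$ is $1$ if $C$ holds and $0$ otherwise.

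\section{Primes of potentially ordinary reduction}\label{sec1}

Throughout, $p$ is odd and unramified in $K$.

\subsection{Selmer groups}
Let $\Sigma$ be a finite set of primes different from $p$, and $G_{K,\Sigma}$ the Galois group of the maximal extension of $K$ unramified outside $\Sigma\cup\{p\}$. We consider representations of $G_{K,\Sigma}$ of the form
\[
V=W\otimes\xi^{-1}.
\]
Here $W$ is a two-dimensional representation of $G_\Q$ with determinant $\eps$ and a $G_{\Q_p}$-stable line $W^+$, and $\xi$ is an anticyclotomic character. Put $V^+=W^+\otimes\xi^{-1}$ and $V^-=V/V^+$. Then $V^*(1)\cong V^c$. Define
\[
\Sel(V)=\ker\Bigl(H^1(G_{K,\Sigma},V)\to\bigoplus_{w\mid p}H^1(K_w,V^-)\Bigr).
\]

\begin{definition}
We call $V$ \emph{generic} (for $\Sigma$) if the following hold.
\begin{enumerate}
\item[(G1)] $V$ is absolutely irreducible.
\item[(G2)] For $w\mid p$, the characters $V^+,V^-,\one,\eps$ of $G_{K_w}$ are distinct.
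\item[(G3)] For $w$ above $\Sigma$, we have $H^0(K_w,V)=0$, and $\eps(\Fr_w)^{-1}$ is not an eigenvalue of $\Fr_w$ on $V$.
\end{enumerate}
\end{definition}

These conditions are open in families. By duality, (G3) implies that $V$ has no local quotient $\eps$ and that $\RG(K_w,V)=0$ for $w$ above $\Sigma$. The Selmer complex
\[
C(V)=\mathrm{Cone}\Bigl(\RG(G_{K,\Sigma},V)\to\bigoplus_{w\mid p}\RG(K_w,V^-)\Bigr)[-1]
\]
is perfect in families and commutes with base change \cite{Nek06}. For generic $V$, duality and the Euler characteristic formulas show that its only cohomology groups are $H^1=\Sel(V)$ and $H^2$, and that they have the same dimension.

Let $f$ be a weight two newform with trivial character, $\pi$ its automorphic representation, and $W_f$ its Galois representation over $\Phi$, with determinant $\eps$. Let $\chi$ be a ring class character. Replacing $\chi$ by $\chi^{-1}=\chi^c$ changes neither the $L$-function nor the Selmer rank. Put $V_0=W_f\otimes\chi^{-1}$.

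\begin{assumption}\label{ass}
The form $f$ has no CM. There is a $G_{\Q_p}$-stable line $W_f^+$ with potentially unramified quotient. For $w\mid p$, the character $V_0^-$ of $G_{K_w}$ is nontrivial.
\end{assumption}

The last condition is automatic for potentially good reduction, by the Weil bounds. Let $S$ be a finite set of primes different from $p$ which contains $2$ and all such primes at which $f$, $K$ or $\chi$ ramifies.

\begin{lemma}\label{V0}
$V_0$ is generic for $S$, and $\Sel(V_0)=H^1_f(K,V_0)$.
\end{lemma}

\begin{proof}
(G1) holds because $f$ has no CM. By duality $V_0^+\ne\eps$, and the rest of (G2) follows from the Hodge--Tate weights. (G3) holds because $V_0$ is pure of weight $-1$. For $w\mid p$ we have $H^1_f(K_w,V_0^-)=0$. So $H^1_f(K_w,V_0)$ lies in the image of $H^1(K_w,V_0^+)$, and both have dimension $[K_w:\Q_p]$.
\end{proof}

\subsection{Quaternion algebras and test vectors}\label{quat}
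Let $\sT$ be the torus $K^\times/\Q^\times$. By the theorem of Tunnell and Saito \cite[Chapter~1]{YZZ}, there is a unique quaternion algebra $B\supset K$ such that $\pi$ transfers to a representation $\pi^B$ of $G=B^\times/\Q^\times$ with
\[
\Hom_{\sT(\Q_\ell)}(\pi^B_\ell\otimes\chi,\mathbf C)\neq0\quad\text{for all primes }\ell.
\]
These spaces are then lines. The algebra $B$ is definite if the root number of $L(f/K,\chi,s)$ is $+1$, and indefinite otherwise. It is split at $p$: the only other possibility is that $\pi_p$ is special, $p$ is inert and $V_0^-=\one$.

Let $D$ be the discriminant of $K$. Identify $B_p$ with $M_2(\Q_p)$ so that $\sqrt D=\left(\begin{smallmatrix}0&D\\1&0\end{smallmatrix}\right)$. Let $N$ be the upper unipotent subgroup and $t=\diag(p,1)$. Let $U_m\subset\mathrm{PGL}_2(\Z_p)$ be the preimage of $N(\Z/p^m)$, and $\sT_m$ the image of $1+p^mO_p$ in $\sT(\Q_p)$.

For $\ell\in S$, let $e'_\ell$ be the average of $\chi(\tau)\tau$ over the maximal compact subgroup of $\sT(\Q_\ell)$. If $\ell$ is not split in $K$, put $e_\ell=e'_\ell$. If $\ell$ is split, make $\sT(\Q_\ell)$ diagonal, let $n_i$ be the average over $N(\ell^i\Z_\ell)$, and put $e_\ell=e_\ell'(n_0-n_{-1})$.

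The idempotent $e_\ell$ has rank at most one on any irreducible representation, and the toric functional is nonzero on $e_\ell\pi_\ell^B$. In the split case this is seen in the Kirillov model, where $e_\ell$ projects onto the function $\chi^{-1}$ supported on $\Z_\ell^\times$. Put $e=\prod_\ell e_\ell$.

We fix a neat tame level $U^p$. Outside $S$ it comes from a maximal order containing $\cO_K$. At $\ell\in S$ it fixes $e_\ell\pi_\ell^B$ and is normalized by the compact groups used to define $e_\ell$.

\section{Iwasawa theory}\label{sec2}

Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension of $K$, and $\Lambda=\cO\llbracket\Gamma\rrbracket$. Let $\Psi\colon\sT(\Q)\backslash\sT(\A_f)\to\Lambda^\times$ be the product of $\chi$ and the tautological character.

\subsection{Hida families}\label{hida}
If $B$ is definite, let $X_m=G(\Q)\backslash G(\A_f)/U^pU_m$ and $\bM=\varprojlim_m\cO[X_m]^{\ord}$. If $B$ is indefinite, let $X_m$ be the compact Shimura curve of level $U^pU_m$, with Jacobian $J_m$, and let $\bM=\varprojlim_m(T_pJ_m\otimes\cO)^{\ord}$. Let $\TT$ be the algebra generated on $\bM$ by the $T_\ell$ for $\ell\notin S\cup\{p\}$, by $U_p$, and by the diamond operators. A point of $\TT$ is \emph{classical} if it comes from some $X_m$.

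We use the following facts from Hida theory \cite{Hid88,Hid89,Fou}.
\begin{enumerate}[(i)]
\item For definite $B$, the module $\bM$ is finite free over $\cO\llbracket1+p\Z_p\rrbracket$, the ring $\TT$ is reduced, and classical points are Zariski dense.
\item Near a point of $\TT[1/p]$ satisfying (G1) and (G2) for some $\xi$, there is a family $W^+\subset W$ with $\tr W(\Fr_\ell)=T_\ell$.
\item For indefinite $B$, the ring $\TT$ is \'etale over weight space at the point $x_0$ defined by $f$. Classical points are dense in its component. Near $x_0$ the module $e\bM[1/p]$ is free of rank two and realizes $W$.
\end{enumerate}
For a point $y=(x,\xi)$ of $\TT\llbracket\Gamma\rrbracket$, where $\xi$ is a specialization of $\Psi$, write $V_y=W_x\otimes\xi^{-1}$. Put $y_0=(x_0,\chi)$.

For definite $B$, an \emph{eigenform} with values in a complete local domain $R$ is a $\TT$-linear map $\bM\to R$. Equivalently, it is a continuous function $\phi$ on $G(\Q)\backslash G(\A_f)/U^pN(\Z_p)$ which is an eigenvector of the $T_\ell$ and satisfies
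\[
\sum_{n\in N(\Z_p)/N(a\Z_p)}\phi(gn\diag(a,1))=\alpha(a)\phi(g)\qquad(0\ne a\in\Z_p)
\]
for a character $\alpha\colon\Q_p^\times\to R^\times$. Its Galois representation has $W^+=\alpha\eps$.

In either case, let $\phi_0\in e\pi^B$ be the ordinary eigenvector which is spherical outside $S\cup\{p\}$. It is unique up to a scalar.

\subsection{Toric periods and Heegner classes}\label{periods}
We recall constructions from \cite{How,LV,Fou}. For $r\geq m$ and $b\in\Z_p$, a matrix computation gives
\begin{equation}\label{norm}
(1+p^rb\sqrt D)\,t^{r+1}\in t^r\begin{pmatrix}1&bD\\0&1\end{pmatrix}t\,U_m .
\end{equation}

Let $B$ be definite. Let $\phi$ be an eigenform of any tame level, and $\xi$ a continuous character of $\sT(\Q)\backslash\sT(\A_f)$. Let $\sT^p\subset\sT(\A_f^p)$ be a neat open compact subgroup under which the summand below is invariant. Modulo an open ideal, $\phi$ is $U_m$-invariant and $\xi$ is trivial on $\sT_m$ for some $m$. By \eqref{norm}, the sum
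\begin{equation}\label{riemann}
\alpha(p)^{-r}\sum_{\tau\in\sT(\Q)\backslash\sT(\A_f)/\sT^p\sT_r}\phi(\tau t^r)\xi(\tau)
\end{equation}
modulo that ideal is independent of $r\geq m$. Let $P(\phi,\xi)$ be its limit multiplied by $\mathrm{vol}(\sT^p)\in\Q^\times$. It does not depend on $\sT^p$, and $P(\tau\phi,\xi)=\xi(\tau)^{-1}P(\phi,\xi)$ for $\tau\in\sT(\A_f^p)$.

Let $B$ be indefinite. Fix $\eta=T_{\ell_0}-\ell_0-1$, with $\ell_0$ chosen so that $\eta$ sends divisors to divisors of degree zero on every geometric component. Let $[g]\in X_m$ be the CM point given by $g\in G(\A_f)$ and a fixed point of $K^\times$ in $\mathbf C\smallsetminus\mathbf R$. Replace $\phi(\tau t^r)$ in \eqref{riemann} by the Kummer class of $\eta[\tau t^r]$, and the sum by corestriction. For one of the two choices of fixed point, this defines
\[
\kappa\in H^1(G_{K,S},\bM\mathbin{\hat\otimes}\Lambda(\Psi^{-1})).
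\]
We project it to $W$ near $x_0$, and write $\kappa_y\in H^1(G_{K,S},V_y)$ for its specializations.

\begin{lemma}\label{selmerclass}
Near $y_0$, the class $\kappa$ lies in $H^1(C(W\otimes\Psi^{-1}))$.
\end{lemma}

\begin{proof}
By (G2), near $y_0$ the cohomology of $V^-$ at $w\mid p$ is locally free and concentrated in degree one. The image of $\kappa$ in it vanishes when $x$ is classical and $\xi$ has finite order, because Kummer classes lie in $H^1_f$. These points are Zariski dense.
\end{proof}

We use the formulas of Waldspurger and Yuan--Zhang--Zhang in the following form \cite[Chapter~1]{YZZ}.

\begin{theorem}\label{GZ}
Let $\xi$ be a ring class character. If $B$ is definite and $L(f/K,\xi,1)=0$, then the $\xi$-period of every vector of $\pi^B$ is zero. If $B$ is indefinite and $L'(f/K,\chi,1)=0$, then the $\chi$-Heegner point of every vector of $\pi^B$ is torsion. In that case $\kappa_{y_0}=0$.
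\end{theorem}

\subsection{Non-vanishing in the anticyclotomic direction}
The following is a special case of \cite[Corollary~2.10]{CV05}.

\begin{theorem}[Cornut--Vatsal]\label{CV}
Let $G'$ come from a definite quaternion algebra which contains $K$ and is split at $p$. Let $X=G'(\Q)\backslash G'(\A_f)/U$ with $U$ open compact. Let $\sigma_1,\dots,\sigma_n\in\sT(\A_f)$ have $p$-components which are distinct modulo $\sT(\Q)$. For large $r$, the set $\{(\sigma_i\tau t^r)_i:\tau\in\sT(\A_f)\}\subset X^n$ is a union of products of fibres of the reduced norm.
\end{theorem}

The next deduction follows \cite{CV07}. We include it because our $\chi$ and $K$ are arbitrary.

\begin{proposition}\label{nonvanish}
If $B$ is definite, then $P(\phi_0,\Psi)\ne0$. If $B$ is indefinite, then the image of $\kappa$ in $H^1(G_{K,S},W_f\otimes\Psi^{-1})$ is not $\Lambda$-torsion.
\end{proposition}

\begin{proof}
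Let $\Delta$ be the finite kernel of $\sT(\Q)\backslash\sT(\A_f)/\sT^p\to\Gamma$. Let $\Delta_1$ be the subgroup of elements with a representative in $\sT(\A_f^p)$. Using such representatives, put $\phi_1=\sum_{\sigma\in\Delta_1}\chi(\sigma)\sigma\phi_0$. The product of the toric functionals away from $p$ is nonzero on $\phi_0$, and takes $\#\Delta_1$ times that value on $\phi_1$. So $\phi_1\neq0$. Theorem~\ref{CV} applies to representatives $\sigma_i$ of $\Delta/\Delta_1$.

Suppose that $B$ is definite and $P(\phi_0,\Psi)=0$. Then
\begin{equation}\label{relation}
\sum_i\chi(\sigma_i)\phi_1(\sigma_i\tau t^r)=0
\end{equation}
for all $\tau$ and all large $r$. Take $r$ even and vary one coordinate in Theorem~\ref{CV}. We find that $\phi_1\cdot(1+\eta_K\circ\nr)$ factors through the reduced norm. It is cuspidal, hence zero. So $\pi\cong\pi\otimes\eta_K$, which is impossible since $f$ has no CM.

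Suppose that $B$ is indefinite. The cohomology group in question is torsion free by (G1), so suppose that the class is zero. After scaling, view $\phi_1\circ\eta$ as a $\Q$-morphism from a Shimura curve to an abelian variety whose endomorphisms contain the relevant eigenvalues and values of $\chi$. The sums \eqref{relation} for this morphism are torsion points. Their order is bounded, because almost all inert primes split completely in the ring class tower. So a nonzero multiple $\psi$ of $\phi_1\circ\eta$ satisfies \eqref{relation} exactly.

Modulo a large inert prime $\ell$, the CM points become supersingular. The supersingular points form the set $X$ of the definite algebra obtained by adding $\ell$ and $\infty$ to the ramification of $B$ \cite[\S3]{CV05}. By Theorem~\ref{CV}, the reduction of $\psi$ is constant on the supersingular points of the component containing the $[t^r]$ with $r$ even. So the values of $\psi$ at any two points of this component with CM by $K$ agree modulo infinitely many primes, and are equal. Thus $\psi$ is constant on this component, and by Galois conjugation on each component. As $\eta$ acts invertibly on $\pi^B$, we get $\phi_1=0$, a contradiction.
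\end{proof}

\subsection{Periods of translates}
The next lemma applies to any definite $B\supset K$ split at $p$, with $S$ containing its ramified primes and $e$ defined as in \S\ref{quat}.

\begin{lemma}\label{translates}
Let $\II$ be the quotient of $\TT$ by a minimal prime, and $\phi=e\phi$ an $\II$-valued eigenform. Let $\fP$ be a prime of $\II\llbracket\Gamma\rrbracket$ with $\fP\cap\II=0$. Assume that $H^0(K_w,V_\fP)=0$ for all $w$ above the split primes of $S$. If $P(\phi,\Psi)$ vanishes at $\fP$, then so does $P(h\phi,\Psi)$ for every $h\in G(\A_f^p)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the span over $\Frac\II$ of the translates of $\phi$. Let $\bar P$ be the period modulo $\fP$, a $\Frac\II$-linear functional on $\Pi$. Let $\Pi_S$ be the span of the translates at $S$. At a classical point, any $v\in e\Pi_S$ is proportional to $\phi$, by multiplicity one. By density, $e\Pi_S$ is spanned by $\phi$. So $\bar P(e\Pi_S)=0$.

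We remove the idempotents one prime at a time. We have $\bar P(v)=\bar P(e'_\ell v)$, which settles nonsplit $\ell$.

Let $\ell$ be split, $t_\ell=\diag(\ell,1)$ and $v=e'_\ell v$. Let $Q$ be the minimal polynomial of $t_\ell$ on the image of $v$ in the Jacquet module. Every character in the unnormalized Jacquet module is a subcharacter of $W|_{G_{\Q_\ell}}$, since this is so at classical points. The assumption on $H^0$ therefore gives $Q(\Psi(t_\ell)^{-1})\neq0$ modulo $\fP$. Hence $\bar P(v)$ is a multiple of $\bar P(v')$, where $v'=Q(t_\ell)v$. Since $v'$ dies in the Jacquet module, it is a finite sum
\[
v'=\sum_i(n_i-n_{i-1})v'=\sum_it_\ell^i\,e_\ell\,t_\ell^{-i}v'.
\]
So $\bar P(v)$ is a combination of values of $\bar P$ on vectors fixed by $e_\ell$. This proves $\bar P(\Pi_S)=0$.

Finally let $\ell\notin S\cup\{p\}$. The orbits of $\sT(\Q_\ell)$ on the Bruhat--Tits tree are indexed by the distance $i$ to the orbit of the base vertex. The $T_\ell$-eigenvalue relation expresses the period at distance $i+1$ through those at distances $i$ and $i-1$. Hence $\bar P(\Pi)=0$.
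\end{proof}

\section{Theta series and Selmer groups}\label{sec3}

In this section $B\supset K$ is any definite quaternion algebra split at $p$. The set $\Sigma$ contains $2$ and the primes at which $B$, $K$, $U^p$ or $\xi$ ramifies, other than $p$.

\subsection{A rank zero converse for $p$-adic eigenforms}

\begin{theorem}\label{rankzero}
Let $\phi\ne0$ be an $\cO$-valued eigenform, with Galois representation $W$. Let $\xi\colon\sT(\Q)\backslash\sT(\A_f)\to\cO^\times$ be a continuous character. Assume that
\begin{enumerate}[(i)]
\item $V=W\otimes\xi^{-1}$ is generic for $\Sigma$;
\item for $\ell\in\Sigma$, the maximal compact subgroup of $\sT(\Q_\ell)$ acts on $\phi$ by $\xi^{-1}$;
\item $P(h\phi,\xi)=0$ for all $h\in G(\A_f^p)$.
\end{enumerate}
Then $\Sel(V)\neq0$.
\end{theorem}

The proof occupies the rest of the section.

\subsection{Hermitian modular forms}\label{herm}
Let $\bG=\mathrm U(2,2)$. Write $m(A)$, for $A\in\GL_2(K)$, and $n(b)$, for $b$ Hermitian, for the usual elements of its Siegel parabolic. A holomorphic form $\cF$ of weight $2k$ has automorphy factor $\det(CZ+D)^{2k}\det(g)^{-k}$. It has Fourier coefficients $a_\cF(\beta,g)$, for Hermitian $\beta\geq0$ and $g\in\bG(\A_f)$. Its \emph{expansion} is the function
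\[
c_\cF(\beta,g,A)=\Nm(\det A)^k\,a_\cF(\beta,g\,m(A)),\qquad g\in\bG(\A_f^p),\ A\in\GL_2(K_p).
\]
For $A_0\in\GL_2(K)$ we have $c_\cF(\beta,m(A_0)g,A_0A)=c_\cF(A_0^*\beta A_0,g,A)$. So divisibility of coefficients can be tested at $A=1$.

We use levels $\bU^p\bU_m$, where $\bU^p$ is neat and fixed, and $\bU_m\subset\bG(\Z_p)$ consists of the elements which modulo $p^m$ lie in the unipotent radical of the standard Borel subgroup. The following lifting property is standard in Hida theory; compare \cite{Hid02}.

\begin{proposition}\label{lift}
Let $\cF$ have weight $2$ and $p$-integral expansion. Suppose that $c_\cF(\beta,g,A)\equiv0\pmod{p^n}$ whenever $\det\beta=0$. Then there is a cusp form of the same level and of some weight $2k\geq6$ whose expansion is congruent to $c_\cF$ modulo $p^n$.
\end{proposition}

\begin{proof}
As $p$ is unramified and the signature is $(2,2)$, the Shimura variety of level $\bU^p$ has a smooth model with dense ordinary locus. Let $\mathrm{Ig}$ be the toroidal Igusa variety of level $\bU^p\bU_m$, with boundary $\partial$. Every component of the special fibre of $\mathrm{Ig}$ or of $\partial$ meets one of the zero-dimensional cusps indexed by $(g,A)$. By the $q$-expansion principle, $\cF$ modulo $p^n$ is a section on $\mathrm{Ig}$ which vanishes along $\partial$.

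The minimal compactification of $\mathrm{Ig}$ is affine, and the higher direct images of $\cO(-\partial)$ on it vanish \cite[Theorem~8.2.1.2]{Lan}. So this section lifts to a $p$-adic cusp form. Extend it by zero to the rest of the ordinary locus at level $\bU_m$. Modulo $p^n$, its product with a sufficiently divisible power of the Hasse invariant is a classical cusp form. That power has expansion $1$ modulo $p^n$.
\end{proof}

We use three kinds of Hecke operators. All preserve integrality of expansions, and act on expansions by formulas independent of $k$.

First, we take the spherical operators at the split primes outside $\Sigma\cup\{p\}$.

Second, let $a=\diag(a_1,a_2)$ with $a_i\in K_p^\times$, $a_2\in O_p$ and $a_1\in a_2O_p$. Put $U_a=\Nm(\det a)^k|\det a|^2\,\bU_m m(a)\bU_m$. Summing over the unipotent radical gives
\begin{equation}\label{Ua}
c_{U_a\cF}(\beta,g,A)=[A^*\beta A\text{ is integral}]\sum_{u\in O_p/(a_1/a_2)}c_\cF\Bigl(\beta,g,A\begin{pmatrix}1&u\\0&1\end{pmatrix}a\Bigr).
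\end{equation}

Third, for each $\ell\in\Sigma$ choose one place $w=w_\ell$ above $\ell$. Let $N_\ell$ be an open compact subgroup of the unipotent radical of the Klingen parabolic, specified in \S\ref{schwartz}. We take the level at $\ell$ to have an Iwahori decomposition with upper part $N_\ell$. For $0\neq a\in\cO_{K_w}$, let $U_{w,a}$ be $m(\diag(a,1))$ followed by the average over $N_\ell$.

If the operators $U_a$ and $U_{w,a}$ have unit eigenvalues, we write these eigenvalues as
\[
\theta_1(a_1)\,(\theta_2\eps)(a_2)\qquad\text{and}\qquad(\theta_w\eps)(a).
\]
We view $\theta_1,\theta_2$ as characters $\theta_{i,v}$ of $G_{K_v}$ for $v\mid p$, and $\theta_w$ as a character of $G_{K_w}$.

\begin{proposition}\label{galois}
Consider such a system of eigenvalues on cusp forms of weight $2k\ge6$. There is a semisimple four-dimensional representation $\rho$ of $G_{K,\Sigma}$, with $\rho^c\cong\rho^*(1)$, whose unramified parameters are the Satake parameters twisted by $|\cdot|^{1/2}$. It has the following properties.
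\begin{enumerate}[(a)]
\item For $v\mid p$, there is a $G_{K_v}$-stable flag with graded pieces $\theta_{1,v}$, $\theta_{2,v}$, $\eps\theta_{2,\bar v}^{-c}$, $\eps\theta_{1,\bar v}^{-c}$, starting from the subobject. Their Hodge--Tate weights are $k$, $k-1$, $2-k$, $1-k$.
\item Suppose that $\theta_{1,v}\ne\eps\theta_{2,v}$ for all $v\mid p$. Then $\rho$ is pure of weight $-1$. Moreover, for $w=w_\ell$, either $\theta_w$ is a subrepresentation of $\rho|_{G_{K_w}}$, or $\theta_w\eps^{-1}$ is a constituent of it.
\end{enumerate}
\end{proposition}

\begin{proof}
The system occurs in a cuspidal representation $\Pi$ with infinitesimal character $(\pm(k-\frac12),\pm(k-\frac32))$. By \cite[Theorem~2.5.2]{Mok} it has an Arthur parameter $\boxplus_i\,\Pi_i\boxtimes S_{d_i}$, with $\Pi_i$ conjugate self-dual and cuspidal. Each $\Pi_i$ is tempered, and has, up to a twist, a Galois representation satisfying local-global compatibility at all finite places \cite{Car}. This defines $\rho$. All members of a local Arthur packet have the semisimplified parameter given by the Arthur parameter \cite{Moe}. So a character $\mu$ of a $\GL_1$-factor in a normalized Jacquet module of $\Pi$ gives a constituent $\mu|\cdot|^{1/2}$ of the Weil--Deligne representation of $\rho$.

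The modulus character of the Borel subgroup is $|a_1|^3|a_2|$. Hence the Jacquet module at $p$ contains $\mu_1\otimes\mu_2$, where $\theta_i=\Nm^{k+1-i}\mu_i|\cdot|^{1/2}$. The $\theta_i$ take unit values, so the Newton and Hodge polygons of $\rho$ agree. Weak admissibility gives (a).

Suppose that some $d_i>1$. Then $\rho$ contains a summand $\sigma\oplus\sigma(1)$. Two weights in (a) are consecutive only if they are the first two or the last two. So $\theta_{1,v}=\eps\theta_{2,v}$ for some $v$. Under the hypothesis of (b), therefore, all $d_i=1$. Then $\rho$ is pure and $\Pi$ is tempered.

Write $\theta_w=\mu|\cdot|^{1/2}$. The character $\mu$ occurs as a first exponent in a normalized Jacquet module of $\Pi_\ell$. By Casselman's criterion, $|\mu|=|\cdot|^s$ with $s\geq0$. It lies in an indecomposable summand of the tempered parameter of $\Pi_\ell$. If this summand has dimension one, $\theta_w$ is a subrepresentation. Otherwise the lowest exponent of the summand is negative, so $\mu|\cdot|^{-1}$ occurs as well.
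\end{proof}

\subsection{The Schwartz function}\label{schwartz}
Write $B=K\oplus jK$ with $j$ integral and $jb=\bar bj$ for $b\in K$. View $B$ as a right $K$-vector space, with $\langle x,x'\rangle$ the $K$-component of $\bar xx'$. The group $\widetilde H=(B^\times\times K^\times)/\Q^\times$ acts by $(b,u)x=bxu^{-1}$. The unitary group $H$ is the subgroup where $\nr b=\Nm u$. The stabilizer of $1$ is $\sT$, embedded diagonally. Put
\[
F(b,u)=\phi(b)\xi(u),
\]
a function on $\widetilde H(\Q)\backslash\widetilde H(\A_f)$.

There is $h_0\in H(\A_f)$ with $F(h_0)\ne0$. Otherwise $\phi$ would be supported where $\eta_K\circ\nr=-1$. That would give $W\cong W\otimes\eta_K$, contrary to (G1).

The Weil representation of $\bG\times H$, with trivial splitting characters, acts on functions $\Xi$ of $x=(x_1,x_2)\in B^2$. Here $m(A)$ sends $\Xi(x)$ to $|\det A|\,\Xi(xA)$. The element $n(b)$ multiplies it by the additive character of $\tr(b\,\beta(x))$, where $\beta(x)$ is the Gram matrix. Outside $\Sigma\cup\{p\}$, let $\Xi_\ell$ be the characteristic function of $L_\ell^2$, where $L_\ell$ is the maximal order.

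\subsubsection*{The primes $\ell\in\Sigma$}
Let $O^\flat=O_\ell$ if $\ell$ is not split, and $O^\flat=\cO_{K_w}\times\cO_{K_{\bar w}}^\times$ if it is split. Choose $i\ge0$ with $\ell^{2i}\in\nr(j)\Z_\ell$, and put $M=\ell^iO_\ell+jO^\flat$. Choose a small lattice neighbourhood $\Omega$ of $1\in B_\ell$, and then a large integer $b$. Put
\[
\Xi_\ell(x)=[x_1\in\ell^bM]\,[x_2\in\Omega],\qquad x^0_\ell=(\ell^bj,1).
\]
Let $N_\ell$ be generated by the substitutions $x_2\mapsto x_2+x_1u$, for $u\in O_\ell$, and by the group of elements $n(\cdot)$ whose average imposes the conditions
\begin{equation}\label{conds}
\langle x_1,x_1\rangle\in\ell^{2b}\nr(j)\Z_\ell,\qquad\langle x_2,x_1\rangle\in\ell^{b+i}O_\ell .
\end{equation}

\begin{lemma}\label{tame}
The function $\Xi_\ell$ is $N_\ell$-invariant and $U_{w,a}\Xi_\ell=|a|\,\Xi_\ell$. If $\Xi_\ell(h^{-1}x_\ell^0)\neq0$ for $h\in H(\Q_\ell)$, then $h$ fixes $F$.
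\end{lemma}

\begin{proof}
Invariance and the case of a unit $a$ are clear. Let $a$ be a uniformizer, and suppose that $x_1a\in\ell^bM$. As $b$ is large, the substitutions do not affect the condition $x_2\in\Omega$. Write $x_1=\ell^b(\gamma_1+j\gamma_2)$. For $x_2\in\Omega$, the conditions \eqref{conds} say that $\gamma_1\in\ell^iO_\ell$ and $\Nm\gamma_2\in\Z_\ell$. Given $\gamma_2a\in O^\flat$, this is equivalent to $x_1\in\ell^bM$.

If $\Xi_\ell(h^{-1}x^0_\ell)\ne0$, then $h^{-1}\cdot1\in\Omega$. So $h$ is the product of some $\tau\in\sT(\Q_\ell)$ and an element close to $1$. In the split case, the unit condition in $O^\flat$ forces $\tau$ into the maximal compact subgroup. By hypothesis (ii), $\tau$ fixes $F$.
\end{proof}

\subsubsection*{The prime $p$}
Let $L=M_2(\Z_p)$ and $\be=\diag(1,0)$. Let $\be'\in L$ have first row zero and $\langle\be,\be'\rangle=1$. These isotropic vectors are an $O_p$-basis of $L$. For $a\in K_p^\times$, the element $d(a)=(\diag(\Nm a,1),\bar a)\in H(\Q_p)$ sends $\be$ to $\be a$ and $\be'$ to $\be'\bar a^{-1}$. For $a\in O_p\cap K_p^\times$,
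\begin{equation}\label{Feigen}
\sum_{n\in N(\Z_p)/N(\Nm a\,\Z_p)}F(hn\,d(a))=\nu(a)F(h),\qquad\nu(a)=\alpha(\Nm a)\xi(a)^{-1}.
\end{equation}
Note that $\nu\eps=V^+$.

Fix $n\geq1$. Let $I_m\subset H(\Q_p)$ be the stabilizer of $L$ and of $\be$ modulo $p^mL$. Choose $m$ so large that, modulo $p^n$, the function $F$ is $I_m$-invariant, $\phi$ is $U_m$-invariant, and $\xi$ is trivial on $\sT_m$. For $b\in O_p\cap K_p^\times$ put
\[
\Xi^{(b)}(x)=[x_1b\in\be+p^mL]\ [\langle x_1,x_1\rangle\in\Z_p]\ [x_2\in x_1O_p+\be'\bar bO_p].
\]
Thus $\Xi^{(1)}(x)=[x_1\in\be+p^mL][x_2\in L]$. We take $\Xi_p=\Xi^{(p^m)}$. Following \eqref{Ua}, define
\[
(\mathcal U_a\Xi)(x)=[\beta(x)\text{ is integral}]\sum_{u\in O_p/(a_1/a_2)}\Xi\bigl(x_1a_1,(x_2+x_1u)a_2\bigr).
\]

\begin{lemma}\label{atp}
\begin{enumerate}[(a)]
\item $\mathcal U_a\Xi^{(b)}=\Xi^{(a_1b)}$.
\item Let $a,b\in O_p\cap K_p^\times$ and $h'\in H(\A_f)$. Assume that $p^m\mid\Nm b$ or that $\langle x_1,x_1\rangle=0$. Then, modulo $p^n$,
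\[
\sum_{h\in H(\Q_p)/I_m}F(h'h)\,\Xi^{(ab)}(h^{-1}x)\equiv\nu(a)\sum_{h\in H(\Q_p)/I_m}F(h'h)\,\Xi^{(b)}(h^{-1}x).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $\mathcal U_a$ are multiplicative in $a$, so we may take $b=1$. Suppose that $\beta(x)$ is integral and $v=x_1a_1\in\be+p^mL$. Write $x_2=v\gamma+\be'\gamma'$. There is $u$ with $(x_2+x_1u)a_2\in L$ if and only if $\gamma\in a_1^{-1}O_p$ and $\gamma'a_2\in O_p$. It is then unique modulo $a_1/a_2$. When $\gamma\in a_1^{-1}O_p$, integrality of $\langle x_1,x_2\rangle$ means that $\gamma'\in\bar a_1O_p$. So these conditions describe the support of $\Xi^{(a_1)}$, on which $\beta(x)$ is indeed integral.

(b) Let $O^0\subset O_p$ be the elements of trace zero. For $z\in O^0$, let $\bar n(z)$ fix $\be'$ and send $\be$ to $\be+\be'z$. The double coset $I_md(a)I_m$ is the disjoint union of the $n\,d(a)I_m$ in \eqref{Feigen}. It is also the disjoint union of the $I_md(a)\bar n(z)$ for $z\in p^mO^0/p^m\Nm a\,O^0$. It therefore suffices to prove
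\[
\Xi^{(ab)}(x)=\sum_z\Xi^{(b)}(d(a)\bar n(z)x).
\]
The second and third conditions defining the two sides agree. Write $x_1=\be\gamma+\be'\gamma'$. On the left, the first condition is $ab\gamma\in1+p^mO_p$ and $\gamma'/\gamma\in p^mO_p$. On the right, it is $ab\gamma\in1+p^mO_p$ and $\gamma'/\gamma+z\in p^m\Nm a\,O_p$. Our assumption gives
\[
\tr(\gamma'/\gamma)=\langle x_1,x_1\rangle/\Nm\gamma\in p^m\Nm a\,\Z_p .
\]
So exactly one $z$ contributes if $\gamma'/\gamma\in p^mO_p$, and none does otherwise.
\end{proof}

\subsection{Fourier coefficients}
Let $\Xi=\Xi^p\otimes\Xi_p$. Fix a neat level $U_H^p$, independent of $n$, which fixes $F$ and $\Xi^p$. Put $U_H=U_H^pI_m$. Let $F_n$ be an $\cO$-valued function on $H(\Q)\backslash H(\A_f)/U_H$ which lifts $F$ modulo $p^n$.

With the Gaussian at infinity, the theta lift $\Theta_n$ of $F_n$ is a holomorphic form of weight $2$ on $\bG$. Its tame level is independent of $n$. Its expansion is
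\begin{equation}\label{expansion}
c(\beta,g,A)=\eps(\det A)\sum_{h}F_n(h)\sum_{\substack{x\in B^2\\ \beta(x)=\beta}}(g\,\Xi^p)(h^{-1}x)\;\Xi_p(h_p^{-1}xA),
\end{equation}
where $h$ runs over $H(\Q)\backslash H(\A_f)/U_H$. This is $p$-integral.

\begin{proposition}\label{theta}
\begin{enumerate}[(a)]
\item Modulo $p^n$, the form $\Theta_n$ is an eigenvector for the operators of \S\ref{herm}. Its eigenvalues are given by a system $\lambda$ independent of $n$, with
\[
\rho_\lambda=V\oplus\one\oplus\eps,\qquad\theta_1=V^+,\qquad\theta_2=\one,\qquad\theta_w=\one .
\]
\item Some coefficient of $\Theta_n$ has valuation bounded independently of $n$, for large $n$.
\item All coefficients with $\det\beta=0$ vanish modulo $p^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The unramified theta correspondence is given by a homomorphism of spherical Hecke algebras, which adds $|\cdot|^{\pm1/2}$ to the Satake parameter \cite[Theorem~7.1]{Howe}. This gives $\rho_\lambda$. By \eqref{Ua}, \eqref{expansion} and Lemma~\ref{atp}, the eigenvalue of $U_a$ is $\eps(a_1a_2)\nu(a_1)$. Lemma~\ref{tame} gives $\theta_w$.

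(b) Let $x^0$ be the adelic basis of $B$ with components $(\be,\be')$ at $p$, $x_\ell^0$ at $\ell\in\Sigma$, and a basis of $L_\ell$ elsewhere. Take a rational basis $x$, and $A\in\GL_2(K\otimes\A_f)$ with $xA=h_0x^0$. The group $H(\Q)$ acts simply transitively on the bases with Gram matrix $\beta(x)$. So $c(\beta(x),m(A^p),A_p)$ is a unit times
\[
\sum_{h\in H(\A_f)/U_H}F_n(h_0h)\,\Xi(h^{-1}x^0).
\]
By Lemma~\ref{atp}(b), replacing $\Xi_p$ by $\Xi^{(1)}$ changes this by a unit modulo $p^n$. Then only the trivial coset contributes outside $\Sigma$. By Lemma~\ref{tame}, the sum is $F(h_0)$ times a positive integer independent of $n$.

(c) We may take $A=1$. A contributing $x$ has $x_1\neq0$, and $x_2\in x_1K$ because $B$ is definite. The $x$ with the given Gram matrix form one $H(\Q)$-orbit. Its stabilizer is $H_x=(x_1,1)\sT(x_1,1)^{-1}$. Unfold \eqref{expansion} and group the terms into $H_x(\A_f)$-orbits. The coefficient becomes an integral combination of the sums
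\begin{equation}\label{orbit}
\sum_{\tau\in\sT(\Q)\backslash\sT(\A_f)/(\sT(\A_f)\cap\tilde hU_H\tilde h^{-1})}F(\tau\tilde h)\pmod{p^n},
\end{equation}
where $\tilde h=(x_1,1)^{-1}h$ and $v=p^mh_p^{-1}x_1\in\be+p^mL$.

Let $r$ be the valuation of $\det v=\langle v,v\rangle$, so that $r\geq m$. Since $\tilde h_p^{-1}\cdot1=p^{-m}v$, we have $\tilde h_p\in\sT(\Q_p)(p^mv^{-1},1)$. For a suitable $u\in1+p^mO_p$, we have $vu=\left(\begin{smallmatrix}1&0\\\gamma&\gamma'\end{smallmatrix}\right)$ with $\gamma\in p^m\Z_p$ and $\gamma'\in p^r\Z_p^\times$. Hence, in $G(\Q_p)$,
\[
v^{-1}\in\sT(\Q_p)\,t^r\diag(\Z_p^\times,1)\,U_m .
\]

Next, $\tilde h_p^{-1}\tau\tilde h_p$ fixes $v$ and multiplies $v^\perp$ by $\zeta=\bar\tau/\tau$. It is the map
\[
x\mapsto x\zeta+v\langle v,x\rangle(1-\zeta)/\langle v,v\rangle .
\]
It lies in $I_m$ if and only if $\zeta\equiv1\pmod{p^r}$, that is, if and only if $\tau\in\sT_r$.

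So \eqref{orbit} is a unit times the sum \eqref{riemann} for a translate of $\phi$ by $G(\A_f^p)$. Since $r\geq m$, that sum is congruent to its limit modulo $p^n$. The limit is zero by hypothesis (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{rankzero}}
Let $\mathbf h$ be the inverse limit of the $\cO$-algebras generated by our operators on finite sums of spaces of cusp forms, of tame level $\bU^p$ and weights $2k\ge6$. By Propositions~\ref{lift} and~\ref{theta}, an operator which kills a suitable such space has $\lambda$-eigenvalue divisible by $p^{n-C}$, with $C$ independent of $n$. So $\lambda$ is a continuous character of $\mathbf h$.

Replace $\mathbf h$ by the corresponding local factor. It is topologically generated by a four-dimensional pseudo-representation of $G_{K,\Sigma}$ and by the characters $\theta_i,\theta_w$, so it is Noetherian. Its classical points are Zariski dense. Indeed, Jacquet modules of irreducible representations have bounded length, so an element vanishing at all classical points is nilpotent.

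Take an irreducible component through $\lambda$. Consider the conditions that $\theta_{1,v}\neq\eps\theta_{2,v}$ for $v\mid p$, and that $\theta_w\eps^{-1}(\Fr_w)$ is not an eigenvalue of $\rho(\Fr_w)$ for $w=w_\ell$. They are open, and hold at $\lambda$ by (G2) and (G3). By Proposition~\ref{galois}, a dense set of classical points therefore has $\rho$ pure, with the flags of (a), and with $\theta_w$ as a subrepresentation.

After a finite cover of the component, the generic representation is a sum of absolutely irreducible $\rho_i$. These spread out to a dense open set over which they stay irreducible. The existence of a stable flag or line with given characters is a closed condition, so it holds on this whole open set.

Let $\rho_1$ be the summand whose specialization at $\lambda$ contains $\one$. By (G2), only $\theta_{2,v}$ among the four characters in (a) specializes to $\one$. So $\theta_{2,v}$ is a constituent of $\rho_1$ for each $v\mid p$. If $\rho_1$ were a character, its classical specializations would have Hodge--Tate weight $k-1$ at both embeddings of $K$. They would then have even motivic weight, contrary to purity. So $\dim\rho_1\geq2$.

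We now use Ribet's argument \cite{Rib76}, \cite[Chapter~1]{BC}. Take a curve through $\lambda$ which meets the open set, normalize it, and complete above $\lambda$. This realizes $\rho_1$ over the fraction field of a complete discrete valuation ring, whose residue field is finite over $\Q_p$. Since $\rho_1$ is irreducible and $\one$ occurs once in its reduction, there is a lattice whose reduction $\bar\rho_1$ has $\one$ as its only simple quotient. So $\bar\rho_1$ has a quotient which is a nonsplit extension
\[
0\to Y\to X\to\one\to0,\qquad Y=V\ \text{ or }\ Y=\eps .
\]

Let $v\mid p$. The second step of the flag gives a $G_{K_v}$-stable subspace of $\bar\rho_1$ whose constituents are $\one$ and possibly $V^+$. By (G2), it surjects onto the quotient $\one$. Hence the class of $X$ at $v$ comes from $H^1(K_v,V^+)$ if $Y=V$, and is zero if $Y=\eps$. If $Y=V$, we have a nonzero element of $\Sel(V)$.

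Suppose that $Y=\eps$, and let $w=w_\ell$. Some $\rho_i$ has the subrepresentation $\theta_w$, so its reduction has nonzero $G_{K_w}$-invariants. Neither $V$ nor $\eps$ has any. So $i=1$ and the invariants surject onto $\one$. Thus $X$ splits at $w$.

Dually, the reduction of some $\rho_i$ has the quotient $\eps$ at $\bar w$. Neither $V$ nor $\one$ has such a quotient. So again $i=1$, and this quotient map splits $X$ at $\bar w$.

The class of $X$ is thus trivial at all places above $\Sigma\cup\{p\}$ and unramified elsewhere. By Kummer theory it lies in $\cO_K^\times\otimes\overline\Q_p=0$, a contradiction. \qed

\section{The $p$-converse theorems for ring class twists}\label{sec4}

We return to $f$, $\chi$ and $B$ as in Section~\ref{sec1}, under Assumption~\ref{ass}.

\subsection{Selmer rank zero}

\begin{proposition}\label{zero}
If $H^1_f(K,V_0)=0$, then $L(f/K,\chi,1)\neq0$.
\end{proposition}

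\begin{proof}
By Lemma~\ref{V0}, the Selmer complex is acyclic near $y_0$. If $B$ were indefinite, this would contradict Lemma~\ref{selmerclass} and Proposition~\ref{nonvanish}. So $B$ is definite. If the $L$-value were zero, then $\phi_0$ and $\chi$ would satisfy the hypotheses of Theorem~\ref{rankzero}, by Theorem~\ref{GZ}. This would give $\Sel(V_0)\neq0$.
\end{proof}

\subsection{Choice of a level raising prime}\label{choice}
Until the end of \S\ref{raising} we assume, for a contradiction, that
\begin{equation}\label{contra}
B\text{ is indefinite},\qquad\dim\Sel(V_0)=1,\qquad L'(f/K,\chi,1)=0 .
\end{equation}

Let $\mathcal X\times\mathcal W$ be a small product of discs around $y_0=(x_0,\chi)$, with ring of functions $R$. On it the Selmer complex has the form $R\to R$, in degrees $1$ and $2$. The differential is zero, because $\kappa$ is a nonzero cocycle. Let $z$ generate $H^1$. Then $\Sel(V_y)$ is the line spanned by $z_y$ for every $y$. Write
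\[
\kappa=\delta z,\qquad\delta\in R .
\]
We have $\delta(y_0)=0$ by Theorem~\ref{GZ}, and $\delta(x_0,\cdot)\neq0$ by Proposition~\ref{nonvanish}.

For $x\in\mathcal X$ put
\[
\mathcal T_x=\ker\bigl(H^1(G_{\Q,S},\ad^0W_x)\to H^1(\Q_p,\Hom(W_x^+,W_x^-))\bigr).
\]
It contains the tangent class of the family $W$. At $x_0$ this class is nonzero, since the family is \'etale over weight space.

\begin{lemma}\label{tangent}
We have $\dim\mathcal T_x\leq1$ for $x$ near $x_0$.
\end{lemma}

\begin{proof}
As $W_x^+\neq W_x^-$, the space $\mathcal T_x$ is the first cohomology of the fibre of a perfect complex. By semicontinuity we may take $x=x_0$. A class in $\mathcal T_{x_0}$ deforms the action of inertia on $W_f^-$, and such deformations form a line. If this action is not deformed, the class is de Rham at $p$. It then lies in $H^1_f(\Q,\ad^0W_f)$, because every $\pi_\ell$ is generic. That group is zero for non-CM $f$ \cite{NT}.
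\end{proof}

Represent $z$ by a continuous cocycle, and identify $V_y$ with $W_x$ as a vector space.

\begin{lemma}\label{tau}
There are $\sigma\in G_\Q\smallsetminus G_K$, acting on $W_f$ as $c$, and $s\in\{\pm1\}$, such that $x\mapsto\tr W_x(\sigma)$ has a simple zero at $x_0$ and $(c+s)z_{y_0}(\sigma^2)\neq0$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset G_K$ be the common kernel of $W_f$ and $\chi$. It is normal in $G_\Q$. The Lie algebra of $G_\Q/\mathcal N$ is reductive and acts absolutely irreducibly on $W_f$ and on $\ad^0W_f$, since $f$ has no CM. So its cohomology with these coefficients vanishes. Hence $z_0=z_{y_0}$ and the tangent cocycle $b$ restrict to nonzero equivariant homomorphisms on $\mathcal N$. Their images span $V_0$ and $\ad^0W_f$.

Take $\sigma=ch$ with $h\in\mathcal N$. The derivative of $\tr W_x(\sigma)$ at $x_0$ is $\tr(c\,b(h))$, a nonzero homomorphism in $h$. Also $z_0(\sigma^2)=z_0(chc)+z_0(h)$. Suppose that this vanished for all $h$. Conjugating $h$ by $g\in G_K$ would give $V_0(g)=V_0(cgc)$. Then $c$ would commute on $W_f$ with an open subgroup of $G_\Q$, which is false. So $h\mapsto(c+s)z_0(\sigma^2)$ is a nonzero homomorphism for some $s$. Choose $h$ outside both kernels.
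\end{proof}

\begin{proposition}\label{prime}
There are a prime $q\notin S\cup\{p,\ell_0\}$, inert in $K$, and a point $y_1=(x_1,\xi_1)$ with the following properties.
\begin{enumerate}[(a)]
\item $T_q-s(q+1)$ has a simple zero at $x_1$, and $\dim\mathcal T_{x_1}\le1$.
\item $V_{y_1}$ is generic for $S$, and $\Sel(V_{y_1})$ is a line on which $\loc_q$ is injective.
\item $\loc_q\kappa_{(x_1,\xi)}$ is zero for $\xi=\xi_1$, but not for all $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Shrink $\mathcal X\times\mathcal W$ so that every $V_y$ is generic, Lemma~\ref{tangent} holds, and
\begin{equation}\label{open}
(\sigma'-s\eps(\sigma'))\,z_y(\sigma'^2)\neq0
\end{equation}
for all $y$ and all $\sigma'$ near $\sigma$. This is possible by Lemma~\ref{tau}, as $\eps(\sigma)=-1$. By Weierstrass preparation we may shrink $\mathcal X$ so that each $\delta(x,\cdot)$ is nonzero and has a zero in $\mathcal W$.

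For $\sigma'$ close enough to $\sigma$, Hensel's lemma gives a simple zero $x_1\in\mathcal X$ of $\tr W_x(\sigma')-s(1+\eps(\sigma'))$. By Chebotarev's theorem we may take $\sigma'=\Fr_q$. Let $\xi_1$ be a zero of $\delta(x_1,\cdot)$.

The eigenvalues of $\Fr_q$ on $W_{x_1}$ are $s$ and $sq$, and each $\xi$ is trivial on $G_{K_q}$. So the unramified cohomology at $q$ is the line $W_{x_1}/(\Fr_q^2-1)$. The map $\Fr_q-sq$ identifies it with the $s$-eigenspace. Thus \eqref{open} says that $\loc_qz_{(x_1,\xi)}\neq0$ for all $\xi\in\mathcal W$. This gives (b) and (c).
\end{proof}

\subsection{The level raised family}\label{raising}
Let $B'$ be the definite quaternion algebra ramified at $q$ and at the primes where $B$ ramifies. Use the tame level $U^p$ away from $q$, and the units of the maximal order at $q$. Define $X'_m$, $\bM'$, $\TT'$ and $e$ for $B'$ and $\Sigma=S\cup\{q\}$. Note that $e_q$ acts trivially at this level.

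The set $X_m'$ is the set of supersingular points of $X_m$ modulo $q$, all of which are defined over $\mathbf F_{q^2}$. This identification respects the Hecke action away from $q$, and $[\tau t^r]$ reduces to the class of $\tau t^r$ \cite[\S3]{CV05}. Consider the maps
\[
\cO[X'_m]\xrightarrow{\ \eta\ }J_m(\mathbf F_{q^2})\otimes\cO=(T_pJ_m\otimes\cO)/(\Fr_q^2-1).
\]
Take ordinary parts, pass to the limit, and project to the line $W_{x_1}/(\Fr_q^2-1)$. We obtain an eigenform $\phi_1=e\phi_1$ on $B'$ with Galois representation $W_{x_1}$. Since $q$ splits completely in our ring class fields over $K$, the definitions in \S\ref{periods} show that $P(\phi_1,\xi)$ is a fixed nonzero multiple of $\loc_q\kappa_{(x_1,\xi)}$. Therefore
\begin{equation}\label{joch}
P(\phi_1,\xi_1)=0,\qquad P(\phi_1,\Psi)\ne0 .
\end{equation}
In particular $\phi_1\neq0$, and $x_1$ defines a point of $\TT'$.

\begin{lemma}\label{DVR}
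The local ring $\TT'_{x_1}$ is a discrete valuation ring. Its generic Galois representation is ramified at $q$.
\end{lemma}

\begin{proof}
Let $R'$ be its completion, a reduced ring of dimension one, and $W'$ the representation over $R'$. At classical points the local component at $q$ is an unramified twist of the Steinberg representation. So, in a basis of eigenvectors, $\Fr_q$ acts on $W'$ by $\diag(sq,s)$. Inertia at $q$ acts through its tame pro-$p$ quotient, with a generator acting by $\left(\begin{smallmatrix}1&\varpi\\0&1\end{smallmatrix}\right)$. Here $\varpi$ lies in the maximal ideal, because $W_{x_1}$ is unramified at $q$.

A tangent vector of $R'/(\varpi)$ gives a class in $\mathcal T_{x_1}$ along which the trace of $\Fr_q$ is constant. By Proposition~\ref{prime}(a), the space $\mathcal T_{x_1}$ is spanned by a class along which this trace is not constant. So our class is zero. The ring $R'$ is topologically generated by traces and by the values of $\alpha$, which are determined by $W'$. So the tangent vector is zero. Hence $\varpi$ generates the maximal ideal, and $\varpi\neq0$.
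\end{proof}

Let $\II$ be the component of $\TT'$ through $x_1$. The module $\bM'_{x_1}$ is torsion free, hence free over $\II_{x_1}$. So a nonzero multiple of $\phi_1$ lifts to an $\II$-valued eigenform $\phi=e\phi$.

By \eqref{joch}, there is a height one prime $\fP\subset y_1$ of $\II\llbracket\Gamma\rrbracket$ at which $P(\phi,\Psi)$ vanishes. We have $\fP\cap\II=0$. Otherwise $\fP$ would be generated by $x_1$, contrary to the second part of \eqref{joch}. Lemma~\ref{translates} applies by Proposition~\ref{prime}(b). So the periods of all translates of $\phi$ vanish on the curve $\mathcal C$ defined by $\fP$.

\begin{lemma}\label{vanish}
For all $y$ in a dense open subset of $\mathcal C[1/p]$, the representation $V_y$ is generic for $\Sigma$ and $\Sel(V_y)=0$.
\end{lemma}

\begin{proof}
Genericity for $S$ holds at $y_1$ and is open. Near $y_1$, the restriction of $V_y$ to $G_{K_q}$ is an extension of $\one$ by $\eps$. By Lemma~\ref{DVR} and $\fP\cap\II=0$, it is ramified on a dense open subset of $\mathcal C$. There (G3) holds at $q$, and $H^1(K_q,V_y)=0$.

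Define $\Sel(V_y)$ using $G_{K,\Sigma}$, and let $\Sel_q(V_y)$ be the kernel of $\Sel(V_y)\to H^1(K_q,\one)$. Adding $\RG(K_q,\one)$ to the local terms of $C(V_y)$ gives a perfect complex whose $H^1$ has dimension $1+\dim\Sel_q(V_y)$. By semicontinuity, it suffices to show that $\Sel_q(V_{y_1})=0$.

At $q$ we have $V_{y_1}=\eps\oplus\one$. Let $u\in\Sel_q(V_{y_1})$, so that $\loc_qu$ lies in the line $H^1(K_q,\eps)$. Apply global reciprocity to $u$ and the conjugate class $z_{y_1}^c\in H^1(G_{K,S},V_{y_1}^*(1))$. The local pairings vanish above $p$, where both classes come from the plus parts. They vanish above $S$, where the local groups are zero. So the pairing at $q$ vanishes.

Now $\loc_qz^c_{y_1}$ is a nonzero unramified class, so it pairs nontrivially with $H^1(K_q,\eps)$. Hence $\loc_qu=0$. Then $u$ is unramified at $q$, and $u=0$ by Proposition~\ref{prime}(b).
\end{proof}

Choose $y=(x,\xi)$ as in Lemma~\ref{vanish} with $\phi_x\neq0$. This is possible since $\fP\cap\II=0$. Then $\phi_x$ and $\xi$ satisfy all the hypotheses of Theorem~\ref{rankzero}, and yet $\Sel(V_y)=0$. So \eqref{contra} is impossible.

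\subsection{Proof of the $p$-converse theorems}

\begin{theorem}\label{main}
Let $f$ be a weight two newform with trivial character, $K$ an imaginary quadratic field and $\chi$ a ring class character. Let $p>2$ be unramified in $K$, and suppose that Assumption~\ref{ass} holds. Put $r=\dim H^1_f(K,W_f\otimes\chi)$. Then $\ord_{s=1}L(f/K,\chi,s)=r$ in each of the following cases:
\begin{enumerate}[(a)]
\item $r=0$;
\item $r=1$ and the root number is $-1$;
\item $r=1$ and $f$ is attached to an elliptic curve $E/\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Case (a) is Proposition~\ref{zero}. Case (b) is the impossibility of \eqref{contra}.

For (c) it remains to show that $r$ is even if the root number is $+1$. In that case, Proposition~\ref{nonvanish} and Theorem~\ref{GZ} give a finite order specialization $\xi$ of $\Psi$ with $L(f/K,\xi,1)\neq0$. By \cite[Theorem~A]{Nek12}, this implies $H^1_f(K,W_f\otimes\xi)=0$, provided that some element of $G_\Q\smallsetminus G_K$ has eigenvalues $\lambda_1,\lambda_2$ on $W_f$ with $\lambda_1^2=1\neq\lambda_2^2$. Such an element exists by Serre's open image theorem.

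In a symplectic family satisfying the Panchishkin condition, the product of the root number and $(-1)^{\dim H^1_f}$ is the same at all pure specializations \cite[Corollary~5.3.2]{Nek07b}. Apply this to $W_f\otimes\mathrm{Ind}_K^\Q\Psi$ at $\xi$ and $\chi$. It follows that $r$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Assumption~\ref{ass} holds, so Theorem~\ref{main} gives the order of vanishing. The middle term of \eqref{BSD} is at most $r$. If $r=1$, the Gross--Zagier formula of \cite{YZZ} provides a non-torsion Heegner point in the $\chi$-part.
\end{proof}

\subsection{Applications to cubic fields and ring class fields}
Let $E/\Q$ have no CM, and let $p>2$ be a prime of potentially good ordinary reduction.

\begin{corollary}\label{cubic}
Let $L$ be a cubic field of discriminant $d<0$, with $p$ unramified in $\Q(\sqrt d)$. For $r\in\{0,1\}$,
\[
\corank_{\Z_p}\Sel_{p^\infty}(E/L)=r\ \Longrightarrow\ \ord_{s=1}L(E/L,s)=\rk_\Z E(L)=r .
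\]
\end{corollary}

\begin{proof}
The Galois closure of $L$ is cut out over $K=\Q(\sqrt d)$ by a cubic ring class character $\chi$, and $\mathrm{Ind}_L^\Q\one=\one\oplus\mathrm{Ind}_K^\Q\chi$. The three ranks decompose accordingly, and each summand has Selmer rank at most one. Theorem~\ref{thmA} treats the second summand.

Let $r_0$ be the Selmer corank of $E/\Q$. By the $p$-parity theorem \cite{DD} and by \cite{FH}, there is an imaginary quadratic field $K_0$, split at $p$, such that the twist of $E$ by $K_0$ has analytic rank $1-r_0$. By Gross--Zagier and Kolyvagin, $E/K_0$ then has Selmer corank one. Theorem~\ref{thmA} for $K_0$ and the trivial character treats the first summand.
\end{proof}

\begin{corollary}\label{ringclass}
Let $p$ be unramified in $K$, and let $K'/K$ be a subextension of a ring class field. Assume that $L(E/K,\chi,s)$ has root number $-1$ for every character $\chi$ of $\Gal(K'/K)$. If $\Sel_{p^\infty}(E/K')$ has corank $[K':K]$, then
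\[
\ord_{s=1}L(E/K',s)=\rk_\Z E(K')=[K':K]
\]
and $\Sha(E/K')$ is finite.
\end{corollary}

\begin{proof}
By Theorem~\ref{thmA}, no $r_p(E,\chi)$ is zero. Their sum is $[K':K]$, so all equal $1$, and Theorem~\ref{thmA} gives the ranks. For each $\chi$ there is then a non-torsion Heegner point, so the $\chi$-part of $\Sha(E/K')$ is finite by \cite[Theorem~3.2]{Nek07a}.
\end{proof}

\end{document}
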